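# Exponential mixing for geodesic flows with unbounded negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burns, Masur, Matheus and Wilkinson proved exponential mixing for the geodesic flow of negatively curved surfaces with singularities modelled on the surface of revolution of $y=x^r$, $r>2$. We replace their asymptotic, convexity and higher-derivative hypotheses by one scale-invariant bound on the gradient of the curvature, and we extend the theorem to all dimensions. The result covers singularities of every order $r>1$ and complete cusps of variable curvature. It is uniform over expanding families of finite covers.

## 1. Introduction

### Known results

On closed negatively curved manifolds the geodesic flow mixes exponentially for Liouville measure. This is due to Dolgopyat [D] for surfaces and to Liverani [Li] in all dimensions. For finite-volume hyperbolic manifolds it is due to Ratner [Ra] and Moore [Mo]. Li and Pan [LP] treat the Bowen–Margulis–Sullivan measure of geometrically finite hyperbolic manifolds. In variable curvature with exactly hyperbolic cusps, Guedes Bonthonneau and Weich [GW] construct the Ruelle–Pollicott resonances.

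For incomplete metrics, the best exponential mixing result I know is the following.

**Theorem** (Burns–Masur–Matheus–Wilkinson [BMMW2]). *Let $\bar S$ be a closed surface. Let $S=\bar S\setminus\{p_1,\dots,p_k\}$ carry a negatively curved $C^5$ metric with completion $\bar S$ and geodesically convex universal cover. Let $\delta_i$ be the distance to $p_i$, and suppose that near $p_i$, for some $r_i>2$,*
$$K=-r_i(r_i-1)\delta_i^{-2}+O(\delta_i^{-1}),\qquad |\nabla^jK|=O(\delta_i^{-2-j})\quad(j=1,2,3).$$
*Then the geodesic flow is exponentially mixing.*

### New results

**Theorem A.** *Let $\bar S$ be a closed connected surface. Let $S=\bar S\setminus\{p_1,\dots,p_k\}$ carry a negatively curved $C^3$ metric whose completion is $\bar S$, with its usual topology. Suppose that $K\to-\infty$ at each $p_i$ and that*
$$|\nabla K|\le C|K|^{3/2}.$$
*Then $S$ has finite area and its geodesic flow is exponentially mixing.*

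This contains the theorem of [BMMW2]. It also allows the profiles $y=x^r$ for all $r>1$, the profile $y=e^{-1/x}$, and singularities with no asymptotic model.

For the general statement, let $N$ be a connected manifold of dimension $n\ge2$ with a $C^3$ metric, possibly incomplete. Let $R$ be its curvature tensor. Call $N$ **admissible** if, for some $a\in(0,1)$:

- **(A1)** $|R|\ge a$, and all sectional curvatures at $x$ are at most $-a|R|(x)$;
- **(A2)** $|\nabla R|\le a^{-1}|R|^{3/2}$;
- **(A3)** $|R|\to\infty$ along every Cauchy sequence that does not converge in $N$.

The natural length scale is $\sigma=a|R|^{-1/2}$. Let $\pi:M=T^1N\to N$ be the unit tangent bundle, $m$ the Liouville measure, and $\varphi_t$ the geodesic flow, with generator $X$.

Let $d_\star$ be the length metric on $N$ given by the norm $|W|/\sigma$. On $M$, let $d_\star$ be given by the norm $|W|/\sigma+|V|$, where $W$ and $V$ are the horizontal and vertical components. Write $\|f\|_\theta$ for the supremum norm plus the $\theta$-Hölder seminorm for $d_\star$. Since $\sigma\le1$, this is at most the Hölder norm for the Sasaki metric.

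**Exponential mixing** means that for every $\theta\in(0,1]$ there are $c,C>0$ such that, with $\hat m=m/m(M)$,
$$\Big|\int (f\circ\varphi_t)\,g\,d\hat m-\int f\,d\hat m\int g\,d\hat m\Big|\le Ce^{-ct}\|f\|_\theta\|g\|_\theta\qquad(t\ge0).\tag{1}$$

**Theorem B.** *Let $N$ be admissible with $\int_N\sigma^{-1}<\infty$, and let $\Sigma$ be the mean value of $\sigma^{-1}$. Suppose that every bounded locally Lipschitz function $u$ on $N$ satisfies*
$$\inf_{u_0\in\mathbb C}\int_N|u-u_0|^2\le P\int_N\sigma|\nabla u|^2.\tag{P}$$
*Then almost every geodesic is complete, and (1) holds with $c,C$ depending only on $n,a,\theta,P,\Sigma$.*

Say that $N$ has **amenable ends** if there is a compact set $N_0$ such that, for each component $E$ of $N\setminus N_0$, the image of $\pi_1(E)$ in $\Gamma=\pi_1(N)$ is amenable.

**Theorem C.** *Let $N$ be admissible, with amenable ends and $\int_N\sigma^{-1}<\infty$. Then (P) holds, so the geodesic flow is exponentially mixing. The constants in (1) are uniform over any family of finite covers whose Schreier graphs, for a fixed finite subset of $\Gamma$, have a uniform spectral gap.*

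**Corollary D.** *The geodesic flow is exponentially mixing in each of the following cases.*

1. *$N$ is negatively curved, of any dimension, and outside a compact set it is a finite union of horns $dx^2+x^{2r}g_F$, $0<x<x_0$. Here $(F,g_F)$ is a closed flat manifold and $r>1$.*
2. *$N$ is smooth, complete and of finite volume, with pinched negative curvature and bounded $\nabla R$.*
3. *$N=\Gamma(q)\backslash\mathbb H$, $q\ge2$, carries the Weil–Petersson metric lifted from $\mathcal M_{1,1}$. In this case the constants are independent of $q$.*

Hypothesis (P) cannot be dropped from Theorem B (see §5). The results do not cover cone points. Nor do they cover higher-dimensional Weil–Petersson moduli spaces, where (1) is false [BMMW1].

### Method and credits

For each frequency $\lambda$ we approximately solve
$$\sigma(X+i\lambda)h+\varepsilon Dh=\sigma g,$$
where $D$ is an artificial damping term. The function $Dh$ has zero mean along stable leaves, so its correlations decay exponentially. On the other hand, $D$ is coercive on functions that are regular along unstable leaves. An $L^2$ energy estimate then bounds $h$ uniformly in $\lambda$. No Markov structure or earlier mixing theorem is used.

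The metric $d_\star$ and the time change below come from [BMMW2]. The use of Laplace transforms and non-integrability follows [D, Li], and the scale $|\lambda|^{-1/2}$ is that of Tsujii [Ts]. Subtracting $Dh$ is an $L^2$ analogue of coupling [Y]. Section 2 adapts classical horosphere geometry [HI], and Section 5 uses ideas of Brooks [Br1, Br2].

## 2. Geometry

In this section $N$ is admissible, and constants depend only on $n$ and $a$. We work on the universal cover $\tilde N$ and on $\tilde M=T^1\tilde N$. We write $\sigma(v)=\sigma(\pi v)$. The function $\sigma$ is $C^1$, and
$$\sigma\le1,\quad|\nabla\sigma|\le\tfrac12,\quad \sec\le-a^3\sigma^{-2},\quad|R|\le\sigma^{-2},\quad|\nabla R|\le\sigma^{-3}.$$

A $d_\star$-Cauchy sequence in $N$ is Cauchy and has $\log\sigma$ bounded, so it converges by (A3). Thus closed $d_\star$-balls in $N$ and $\tilde N$ are compact.

It follows that the flow $\psi_\tau$ of $\sigma X$ is complete. It preserves $\mu=\sigma^{-1}m$. Its linearization is
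$$\nabla_\tau W=\sigma V+d\sigma(W)v,\qquad \nabla_\tau V=-\sigma R(W,v)v,$$
so $\psi_\tau$ is $e^{C|\tau|}$-Lipschitz for $d_\star$. If $\mu(M)<\infty$, Poincaré recurrence shows that $\int\sigma(\psi_\tau v)\,d\tau$ diverges in both time directions for almost every $v$. In that case almost every geodesic is complete.

Along a unit-speed geodesic, put $\tau(s,t)=|\int_s^t du/\sigma|$.

**Lemma 1.** *Consider a geodesic starting at time $0$.*

*(i) The shape operator $U$ of the spheres about its initial point satisfies $\sigma U\ge c_1$. It satisfies $\sigma U\le C_1$ where $\tau(0,t)\ge1$.*

*(ii) Let $W$ be a normal Jacobi field. Assume either that $W(0)=0$, or that $W'=UW$ for a symmetric $U$ with $c_1\le\sigma U\le C_1$ throughout. Then for $0\le s\le t$,*
$$|W(s)|\le e^{-c\tau(s,t)}|W(t)|,\qquad \frac{|W(s)|}{\sigma(s)}\le Ce^{-c\tau(s,t)}\frac{|W(t)|}{\sigma(t)}.$$
*If $\tau(0,t)\ge1$, the last expression also bounds $|W'(s)|$.*

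*Proof.* For small $c_1$, the function $u=c_1/\sigma$ satisfies $u'+u^2\le a^3\sigma^{-2}$. Riccati comparison gives $U\ge u$. If $\tau(0,t)\ge1$, then $t\ge\sigma(t)/2$. Comparison with constant curvature on $[t-\sigma(t)/2,t]$ then gives the upper bound.

Put $j=|W|$. Then $j'\ge c_1j/\sigma$, which gives the first estimate of (ii). Also $j''\ge a^3j/\sigma^2$. Where $\sigma U\le C_1$, we have $j'\asymp j/\sigma\asymp|W'|$, and hence $j''\ge cj'/\sigma$. This gives the other estimates there. On the initial piece $\tau(0,\cdot)\le1$, use that $j$ increases, that $\sigma$ varies by a bounded factor, and that $|W''|\le j/\sigma^2$. ∎

The next lemma shows in particular that geodesic convexity is automatic.

**Lemma 2.** *(i) For $p\in\tilde N$, the map $\exp_p$ is a diffeomorphism from its domain onto $\tilde N$. Any two points are therefore joined by a unique geodesic $[p,y]$, and it is minimizing.*

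*(ii) $d_\star(p,y)\le\tau([p,y])\le Cd_\star(p,y)$.*

*(iii) If $d_\star(y,y')\le\Lambda$, every $x\in[p,y]$ lies within $d_\star$-distance $C_\Lambda e^{-cd_\star(x,y)}$ of $[p,y']$.*

*Proof.* Consider a path $y(s)=\exp_p(t(s)u(s))$ with $|u(s)|=1$. The field $W=\partial_s\exp_p(tu(s))$ is a normal Jacobi field vanishing at $p$. Its value at $t(s)$ is the normal part of $\dot y$. By Lemma 1,
$$|W(t)|/\sigma(t)\le Ce^{-c\tau(t,t(s))}|\dot y(s)|_\star.\tag{2}$$

(i) The map $\exp_p$ is a local diffeomorphism that does not decrease lengths. So a lift of a $C^1$ path, defined on $[s_1,s_0)$, has a limit $w_0\in T_p\tilde N$. We must show that $w_0$ lies in the domain, and may assume that $w_0$ and the lift are nonzero.

Follow a curve $t=\mathrm{const}$ backwards in $s$, until $s=s_1$ or $t=t(s)$. By (2), this curve has bounded $\star$-length. Hence all the radial segments lie in one compact set, and $w_0$ is in the domain. Thus paths lift, so $\exp_p$ is a covering and therefore a diffeomorphism. The Gauss lemma gives minimality.

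(ii) By (2),
$$\Big|\frac d{ds}\tau([p,y(s)])\Big|\le|\dot y|_\star+\int|W|\sigma^{-2}dt\le C|\dot y|_\star.$$
Integrate along a path from $p$ to $y$.

(iii) Move $y$ to $y'$ and follow the curve $t=\mathrm{const}$ from $x$. By the same computation, $\tau(t,t(s))$ changes by at most $C\Lambda$. If $\tau([x,y])>C\Lambda$, integrate (2). Otherwise the claim is trivial. ∎

Write $d_p=d(p,\cdot)$ and $\mathcal H_p=(\nabla d_p,\ \sigma\nabla^2d_p)$. Let $J(p,q)$ be the Jacobian of the radial map from the unit sphere $S_p\subset T_p\tilde N$ to the sphere about $p$ through $q$.

The Wronskian of the two Jacobi tensors vanishing at $p$ and at $q$ is constant. Evaluating it at $p$, at $q$ and at an interior point $z$ of $[p,q]$ shows that $J$ is symmetric and that
$$J(p,q)=J(p,z)\,J(z,q)\,{\det}_\perp(\nabla^2d_p+\nabla^2d_q)(z).\tag{3}$$
Here $\det_\perp$ is the determinant on the normal space of the geodesic.

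**Lemma 3.** *Let $T=d_\star(p,y)\ge1$. Derivatives are taken along vectors of $\star$-length one.*

*(a) The derivative of $\mathcal H_p(y)$ in $p$ is $O(e^{-cT})$.*

*(b) The covariant derivatives of $\mathcal H_p(y)$ and $\log J(p,y)$ in $y$ are $O(1)$.*

*(c) If $d_\star(x,y)\le\Lambda$, $d_\star(p,q)\le\Lambda$ and $T\ge C_\Lambda$, then*
$$\Big|\log\frac{J(x,p)J(y,q)}{J(y,p)J(x,q)}\Big|\le C_\Lambda e^{-cT}.$$

*Proof.* Parametrize $[p,y]$ by $\gamma:[0,l]\to\tilde N$. In a parallel normal frame, let $A''+\mathcal RA=0$ be the Jacobi equation, with $A(0)=0$ and $A'(0)=I$. Put $U=A'A^{-1}$ and $A_t(u)=A(u)A(t)^{-1}$. For $u\le t$, Lemma 1 gives
$$|A_t(u)|\le1,\qquad |A_t(u)|\le Ce^{-c\tau(u,t)}\sigma(u)/\sigma(t).$$

First move one endpoint $z\in\{p,y\}$ along the sphere about the other, with parameter $s$. The variation field satisfies $|W|/\sigma+|W'|\le Ce^{-c\tau(\cdot,z)}$. Choose the parallel frames $e_i$ so that $|\nabla_se_i|\le C|W'|$ at the fixed endpoint. Since $\nabla_t\nabla_se_i=R(\dot\gamma,W)e_i$, we obtain
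$$|\nabla_se_i|+\sigma^2|\partial_s\mathcal R|\le Ce^{-c\tau(\cdot,z)}.$$
The identity $(A^{\mathsf T}(\partial_sU)A)'=-A^{\mathsf T}(\partial_s\mathcal R)A$ gives $\partial_sU(t)=-\int_0^tA_t^{\mathsf T}(\partial_s\mathcal R)A_t\,du$. Therefore
$$\sigma(t)|\partial_sU(t)|\le C\int_0^te^{-c\tau(u,t)}e^{-c\tau(u,z)}\frac{du}{\sigma(u)}.$$
For $z=p$ and $t=l$, this is $O(e^{-c'T})$. For $z=y$ it is $O(e^{-c\tau(t,l)})$, and so $\partial_s\log J=\int_0^l\operatorname{tr}\partial_sU\,dt=O(1)$.

For radial motion of $y$, use $U'=-U^2-\mathcal R$ and $(\log J)'=\operatorname{tr}U$. Radial motion of $p$ at unit speed fixes $\nabla d_p(y)$. By the Wronskian identity, it changes $U(l)$ at the rate $A_l'(0)^{\mathsf T}A_l'(0)$. Lemma 1 gives $|A_l'(0)|\le Ce^{-cT}/\sigma(y)$. Convexity of the norm of a Jacobi field gives $|A_l'(0)|\le1/l\le C/\sigma(p)$. This proves (a) and (b).

For (c), let $z$ bisect the $\star$-length of $[p,y]$. By Lemma 2, each of the four segments $[x',p']$, with $x'\in\{x,y\}$ and $p'\in\{p,q\}$, contains a point within $\star$-distance $C_\Lambda e^{-cT}$ of $z$. Apply (3) at these points. By (a) and (b),
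$$\log J(x',p')=\log J(x',z)+\log J(z,p')+\log{\det}_\perp(\nabla^2d_y+\nabla^2d_p)(z)+O_\Lambda(e^{-cT}).$$
The main terms cancel in the alternating sum. ∎

For $v\in\tilde M$, put $q=\pi\psi_\tau v$ and define
$$b_v(y)=\lim_{\tau\to\infty}\big(d_q(y)-d_q(\pi v)\big),\qquad j_v(y)=\lim_{\tau\to\infty}\frac{J(y,q)}{J(\pi v,q)}.$$
By Lemmas 2(ii) and 3, these limits exist, even when the geodesic is incomplete. On $\{d_\star(y,\pi v)\le\Lambda\}$, both $\mathcal H_q$ and the logarithm of the ratio converge with error $C_\Lambda e^{-c\tau}$.

Thus $b_v$ is $C^2$, with $|\nabla b_v|=1$ and $\nabla b_v(\pi v)=-v$, and its gradient lines are geodesics. Its Hessian is locally $C\sigma^{-2}$-Lipschitz, vanishes on $\nabla b_v$, and satisfies
$$c_1/\sigma\le\nabla^2b_v\le C_1/\sigma\quad\text{on }(\nabla b_v)^\perp.\tag{4}$$

**Lemma 4.** *(i) If $w=-\nabla b_v(y)$, then $b_w=b_v-b_v(y)$.*

*(ii) There is $\beta\in(0,1)$ such that, if $d_\star(y,\pi v)\le10$ and $d_\star(v,v')\le1$, then $j_v(y)\asymp1$ and, at $y$,*
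$$|\nabla(b_v-b_{v'})|+\sigma|\nabla^2(b_v-b_{v'})|+|\log j_v-\log j_{v'}|\le Cd_\star(v,v')^\beta.$$

*(iii) Suppose that $b_v=b_w$ and $d(\pi v,\pi w)\le c\sigma(v)$. Then $\varphi_tv$ and $\varphi_tw$ exist for the same $t\ge0$. Put $d_t=d(\pi\varphi_tv,\pi\varphi_tw)$, and let $\tau=\tau(0,t)$ along the geodesic of $v$. Then*
$$d_t\le Ce^{-c\tau}d_0,\qquad \frac{d_t}{\sigma(\varphi_tv)}+d_\star(\varphi_tv,\varphi_tw)\le Ce^{-c\tau}\frac{d_0}{\sigma(v)}.$$

*Proof.* (i) The segments $[y,q]$ converge to the ray of $w$. By Lemma 2(iii), this ray stays at bounded $\star$-distance from the ray of $v$. Lemma 3(a) gives $\nabla b_w=\nabla b_v$.

(ii) Take $\tau=c'\log(1/d_\star(v,v'))$, with $c'$ so small that $d_\star(\psi_\tau v,\psi_\tau v')\le1$. Replace the limits by their approximants at this $\tau$ and apply Lemma 3. Every error is $O(e^{-c\tau}+d_\star(v,v'))$. The bound $j_v\asymp1$ follows from Lemma 3(b).

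(iii) Project $[\pi v,\pi w]$ along gradient lines to $\{b_v=0\}$. This gives a path of length at most $Cd_0$. Flow it by $-\nabla b_v$. By (4), Lemma 1(ii) applies to its variation fields, with time reversed.

The $\star$-length of the path stays bounded, so the whole path exists as long as either endpoint does. As in Lemma 2(ii), the values of $\tau(0,t)$ along the geodesics of this family differ by $O(1)$. Integrating Lemma 1(ii) along the path gives the estimates. ∎

Fix $o\in\tilde N$. For $v\in\tilde M$ define
$$\xi=v_o:=\nabla b_{-v}(o),\qquad\eta=-\nabla b_v(o),\qquad s=b_v(o),\qquad\Delta=b_v(o)+b_{-v}(o).$$
So $\xi,\eta\in S_o$ are the vectors at $o$ that are backward and forward asymptotic to $v$. By (4),
$$d_\star(v,v_o)\le Cd(\pi v,o)/\sigma(v)\quad\text{if }d(\pi v,o)\le\sigma(v).\tag{5}$$

**Lemma 5.** *There is $\epsilon_0>0$ with the following properties. Write $\sigma=\sigma(o)$ and $\Omega_o=\{v:|\xi-\eta|<\epsilon_0,\ |s|<\epsilon_0\sigma\}$.*

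*(i) The map $v\mapsto(\xi,\eta,s)$ is a bijection from $\Omega_o$ onto the set of triples satisfying these two inequalities. On $\Omega_o$ we have $d(\pi v,o)\asymp\sigma|\xi-\eta|+|s|$. All vectors based in $B(o,c\sigma)$ belong to $\Omega_o$.*

*(ii) On $\Omega_o$, the number $\Delta$ depends only on $(\xi,\eta)$, and $\Delta(\xi,\eta)\asymp\sigma|\xi-\eta|^2$.*

*(iii) Let $\ell<\epsilon_0$. If $v,v'\in\Omega_o$ are based in $B(o,\ell\sigma)$ and $\xi=\xi'$, then*
$$|\eta-\eta'|\le C\ell\Big(\frac{d(\pi v,\pi v')}{\ell\sigma}\Big)^\beta.$$
*If $|\xi-\eta|\le\ell$ and $|\xi-\eta'|\le\ell$, then*
$$|\Delta(\xi,\eta)-\Delta(\xi,\eta')|\le C\sigma\ell^2\Big(\frac{|\eta-\eta'|}{\ell}\Big)^\beta.$$

*(iv) On $\Omega_o$, the function*
$$w_o(v)=\frac{\det_\perp\nabla^2(b_v+b_{-v})(\pi v)}{j_v(o)\,j_{-v}(o)}$$
*satisfies $w_o\asymp\sigma^{1-n}$, and $\log w_o$ is uniformly $\beta$-Hölder for $d_\star$. If $\mu(M)<\infty$, then $w_o\,dm=d\xi\,d\eta\,ds$ on $\Omega_o$ for almost every $o$.*

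*Proof.* (i), (ii). Given $\xi,\eta$, consider the convex function $F=b_\eta+b_{-\xi}$. It has $F(o)=0$ and $\nabla F(o)=\xi-\eta$. By Lemma 4(i), a vector $v$ has coordinates $\xi,\eta$ exactly when $\pi v$ is a critical point of $F$ and $v=-\nabla b_\eta(\pi v)$. In that case $\Delta=-F(\pi v)$ and $s=-b_\eta(\pi v)$.

Let $\mathcal D=\exp_o\{u\perp\xi+\eta:|u|\le c_0\sigma\}$, where $\epsilon_0\ll c_0\ll1$. Along $\mathcal D$, the fields $\nabla b_{-\xi}$ and $-\nabla b_\eta$ are close to each other and almost normal to $\mathcal D$. By (4), on this disc
$$F(\exp_ou)-\langle\xi-\eta,u\rangle\asymp|u|^2/\sigma.$$
Note that $\xi-\eta\perp\xi+\eta$. So the minimum of $F|_{\mathcal D}$ is attained at an interior point $x$, with
$$d(x,o)\le C\sigma|\xi-\eta|,\qquad -F(x)\asymp\sigma|\xi-\eta|^2.$$

The vector $\nabla F(x)$ is orthogonal to $\mathcal D$. It is also orthogonal to the transverse vector $\nabla b_{-\xi}-\nabla b_\eta$, since both gradients have length one. Hence $\nabla F(x)=0$.

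The geodesic through $x$ tangent to $\nabla b_\eta$ consists of critical points. There are no others: $F$ is constant on the segment between two critical points, and (4) forces that segment to be tangent to $\nabla b_\eta$. On this geodesic $s$ is an arclength parameter, and $|s|\le d(x,o)$ at $x$.

This proves bijectivity, (ii), and the upper bound on $d(\pi v,o)$. Conversely, $|s|\le d(\pi v,o)$. Since $\nabla(b_v+b_{-v})$ vanishes at $\pi v$, we also have $|\xi-\eta|\le Cd(\pi v,o)/\sigma$ whenever $d(\pi v,o)\le\sigma$.

(iii) Put $e=d(\pi v,\pi v')/\sigma\le2\ell$. By (4) and (5), $d_\star(v,v')\le Ce$, and $|\nabla(b_v-b_{v'})|\le Ce$ at $\pi v$. Integrating the Hessian estimate of Lemma 4(ii) from $\pi v$ to $o$ gives $|\eta-\eta'|\le Ce+C\ell e^\beta$. This implies the first bound.

For the second, $\Delta(\xi,\eta)=-\min(b_\eta+b_{-\xi})$, and both minima in question are attained in $B(o,C\ell\sigma)$. On that ball,
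$$|\nabla(b_\eta-b_{\eta'})|\le|\eta-\eta'|+C\ell|\eta-\eta'|^\beta.$$
Since $b_\eta-b_{\eta'}$ vanishes at $o$, the bound follows.

(iv) The bounds on $w_o$ follow from (4), Lemma 4(ii) and the Lipschitz bound on the Hessians. For the formula, take $o$ such that almost every geodesic through $o$ is complete.

Let $T$ be large. For almost every $v$ based in $B(o,\sigma)$, the geodesic of $v$ crosses $\{d_o=T\}$ once in the past, at $p$, and once in the future, at $q$. Define
$$(\xi_T,\eta_T,s_T)=\big(\nabla d_p(o),\,-\nabla d_q(o),\,T-d(\pi v,q)\big).$$
This map is injective. Let $\angle_p,\angle_q$ be the acute angles between the geodesic and the normal to the sphere, and let $\zeta\in S_p$ be its direction at $p$. Then
$$dm=\cos\angle_p\,dA(p)\,d\zeta\,ds_T,\qquad\cos\angle_q\,dA(q)=J(p,q)\,d\zeta.$$
Also $dA(p)=J(o,p)\,d\xi_T$ and $dA(q)=J(o,q)\,d\eta_T$. Therefore
$$d\xi_T\,d\eta_T\,ds_T=\frac{J(p,q)}{J(o,p)J(o,q)\cos\angle_p\cos\angle_q}\,dm.$$

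As $T\to\infty$, the coordinates converge uniformly to $(\xi,\eta,s)$, and the angles tend to zero by Lemma 3(a). By (3) with $z=\pi v$, the density converges uniformly to $w_o$. The argument for (i), applied to $F=d_p+d_q-2T$, shows that the image of the map contains almost every triple in (i). Integrate a continuous function compactly supported in that set of triples, and let $T\to\infty$. ∎

## 3. Estimates at a fixed frequency

Assume the hypotheses of Theorem B. Functions on $M$ are identified with $\Gamma$-invariant functions on $\tilde M$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ now refer to $L^2(M,\mu)$. Note that $m\le\mu$.

Put $\alpha=\min(\beta^2,\theta,\frac12)$. Fix $\lambda\in\mathbb R$ and define functions on $N$ by
$$\ell=\frac{\ell_0}{\sqrt{1+|\lambda|\sigma}},\qquad\rho=\ell\sigma,\qquad\nu=\min(1,|\lambda|\sigma).$$
They satisfy
$$\tfrac12\ell_0^2\nu\le|\lambda|\sigma\ell^2\le\ell_0^2\nu.\tag{6}$$

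We choose two constants depending only on $n$ and $a$. First, $L\ge4$ is large compared with the constants in Lemmas 4(iii) and 5(i). Then $\ell_0$ is small compared with $1/L$, so that:

- $\sigma$, $\rho$ and $\nu$ vary by a factor at most $2$ on each ball $B(o,10L\ell_0\sigma(o))$;
- Lemmas 4(iii) and 5 apply at all the scales $O(L\ell_0)$ that occur below;
- $|\lambda|\Delta(\xi,\eta)\le\frac12$ when $|\xi-\eta|\le\ell$.

From now on constants may depend on $n,a,\theta,P,\Sigma$. **They do not depend on $\lambda$, or on the parameter $\omega$ introduced below.**

### 3.1 Regularity along weak unstable leaves

For continuous $h:M\to\mathbb C$, set
$$G^Lh(v)=\sup_{0<d(y,\pi v)\le L\rho(\pi v)}\big|e^{i\lambda b_{-v}(y)}h(v_y)-h(v)\big|\Big(\frac{\rho(\pi v)}{d(y,\pi v)}\Big)^\alpha.$$
Let $Gh$ be the same expression with $L$ replaced by $1$, and put $[h]=\|Gh\|$. Let $\mathcal B$ be the space of bounded continuous $h$ with $[h]<\infty$, normed by $\|h\|_{\mathcal B}=\|h\|+[h]$.

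For a kernel $k(o,v)$ invariant under the diagonal action of $\Gamma$, we have the *unfolding* identity
$$\int_M\int_{\tilde N}k\,do\,dm=\int_N\int_{\tilde M}k\,dm\,do.$$
By Lemma 5, for $\phi\ge0$, almost every $o$ and $t\le c\sigma(o)$,
$$\int_{d(\pi v,o)\le t}\phi(v_o)\,dm(v)\le Ct^n\int_{S_o}\phi.\tag{7}$$
Define
$$\mathcal A\phi(v)=\rho(\pi v)^{-n}\int_{B(\pi v,\,3L\rho(\pi v))}\phi(v_o)\,do.$$
Balls of radius $t\le\sigma$ in $\tilde N$ have volume $\asymp t^n$. So Cauchy–Schwarz, unfolding and (7) give
$$\|\mathcal A\phi\|\le C\|\phi\|.\tag{8}$$

We also have
$$\|G^Lh\|\le C[h].\tag{9}$$
To see this, put $\hat h(y)=e^{i\lambda b_{-v}(y)}h(v_y)$ and $\rho=\rho(\pi v)$. By Lemma 4(i), replacing $v$ by $v_o$ multiplies $\hat h$ by a constant of modulus one. Suppose that $y,y'\in B(\pi v,L\rho)$ are at most $\rho/4$ apart. Then $|\hat h(y)-\hat h(y')|\le2Gh(v_o)$ for all $o\in B(y,\rho/4)$. Averaging over $o$ and chaining gives $G^Lh\le Gh+C\mathcal AGh$. Now use (8).

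For $0<\omega\le1$ and $k\in\mathcal B$, define
$$\mathcal Tk(v)=\int_0^\infty\exp\Big(-\omega\tau-i\lambda\int_0^\tau\sigma(\psi_{-u}v)\,du\Big)k(\psi_{-\tau}v)\,d\tau.$$

**Lemma 6.** *The function $h=\mathcal Tk$ belongs to $\mathcal B$, is $C^1$ along orbits, and satisfies*
$$\sigma(X+i\lambda)h+\omega h=k,\qquad\operatorname{Re}\langle k,h\rangle=\omega\|h\|^2,\qquad[h]\le C\|k\|_{\mathcal B}.$$

*Proof.* Boundedness, continuity and the equation follow from the definition. The second identity follows because $\psi_\tau$ preserves the finite measure $\mu$. Consequently $p=k-\omega h$ satisfies $\|p\|\le2\|k\|$.

Let $d(y,\pi v)=\delta\rho(\pi v)$ with $\delta\le1$. Put $t_0=b_{-v}(y)$, $v^0=\varphi_{t_0}v$ and $v^1=v_y$. Since $|t_0|\le\delta\rho$, the equation gives
$$|e^{i\lambda t_0}h(v^0)-h(v)|\le\int_{-\delta}^\delta|p(\psi_\tau v)|\,d\tau\le C\delta^{1/2}\Big(\int_{-1}^1|p(\psi_\tau v)|^2d\tau\Big)^{1/2}.\tag{10}$$

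We have $b_{-v^0}=b_{-v^1}$, so Lemma 4(iii) applies to the backward orbits of $v^0$ and $v^1$. Use a superscript $i$ for evaluation at $\varphi_{-t}v^i$. Because $\rho^{-2}=\ell_0^{-2}(\sigma^{-2}+|\lambda|\sigma^{-1})$, the two estimates of that lemma combine to give
$$d_t/\rho^0\le L\delta e^{-c\tau}.$$
The difference $\Phi(t)=h^1-h^0$ satisfies
$$\Phi'-\Big(i\lambda+\frac\omega{\sigma^1}\Big)\Phi=-\frac{k^1-k^0}{\sigma^1}-p^0\Big(\frac1{\sigma^1}-\frac1{\sigma^0}\Big).$$
The right side has modulus at most $C\delta^\alpha e^{-c\tau}(G^Lk+|p|)^0/\sigma^0$. The function $\Phi$ is bounded, and $\int dt/\sigma^1$ diverges over the backward orbit. Integrating the equation therefore gives
$$|h(v^1)-h(v^0)|\le C\delta^\alpha\int_{-1}^\infty e^{-c\tau}(G^Lk+|p|)(\psi_{-\tau}v)\,d\tau.\tag{11}$$
Together, (10) and (11) bound $Gh$ pointwise. Take $L^2(\mu)$ norms, and use (9) and the invariance of $\mu$. ∎

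### 3.2 A coercive quadratic form

Let $\chi(t)=\max(0,1-|t|)$. On $S_o\times S_o$, let $\kappa(\xi,\eta)$ be the multiple of $\chi(|\xi-\eta|/\ell(o))$ that has integral one in each variable. For $h\in\mathcal B$ define
$$\Pi_oh(\eta)=\int\kappa(\xi,\eta)e^{i\lambda\Delta(\xi,\eta)}h(\xi)\,d\xi,\qquad E_o(\xi,\eta)=e^{i\lambda\Delta(\xi,\eta)}h(\xi)-\Pi_oh(\eta).$$
Then
$$\int\kappa(\xi,\eta)E_o(\xi,\eta)\,d\xi=0.\tag{12}$$
Set
$$Q_o=\iint\kappa|E_o|^2=\int_{S_o}|h|^2-\int_{S_o}|\Pi_oh|^2,\qquad Q(h)=\int_NQ_o\frac{do}{\sigma(o)}\le\|h\|^2.$$
Let $h_0(o)$ be the mean of $h$ over $S_o$, and put $H=|h-h_0\circ\pi|+\nu|h|$.

**Lemma 7.** $\|H\|^2\le CQ(h)$.

*Proof.* Fix $o$. We have $\int|\Pi_oh|^2=\iint\mathcal K(\xi,\xi')h(\xi)\overline{h(\xi')}$, where
$$\mathcal K(\xi,\xi')=\int\kappa(\xi,\eta)\kappa(\xi',\eta)e^{i\phi(\eta)}d\eta,\qquad\phi(\eta)=\lambda\big(\Delta(\xi,\eta)-\Delta(\xi',\eta)\big).$$
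Let $\mathcal K_0$ be this kernel with $\phi$ replaced by $0$. Then $|\mathcal K|\le\mathcal K_0$ and $\int\mathcal K_0\,d\xi'=1$.

Suppose that $\ell/4\le|\xi-\xi'|\le\ell/2$. On the support of the integrand, $|\phi|\le1$. If $|\eta-\xi|\le c\ell$ and $|\eta'-\xi'|\le c\ell$, then Lemma 5(ii) and (6) give $|\phi(\eta)-\phi(\eta')|\ge c'\nu$. Each of these two balls carries a fixed proportion of the measure $\kappa(\xi,\eta)\kappa(\xi',\eta)\,d\eta$.

The ratio $|\mathcal K|^2/\mathcal K_0^2$ is the average of $\cos(\phi(\eta)-\phi(\eta'))$ for the square of that measure. Hence $|\mathcal K|\le(1-c\nu^2)\mathcal K_0$ for such pairs $\xi,\xi'$. These $\xi'$ carry a fixed proportion of $\int\mathcal K_0\,d\xi'$. So $\int|\mathcal K|\,d\xi'\le1-c\nu^2$, and Schur's test gives
$$\nu^2\int_{S_o}|h|^2\le CQ_o.$$

If $\nu(o)=1$, this already gives $\int_{S_o}H^2\le CQ_o$. Otherwise $\ell\ge\ell_0/2$. Since $|e^{i\lambda\Delta}-1|\le C\nu$ on the support of $\kappa$, we get $\iint\kappa|h(\xi)-\Pi_oh(\eta)|^2\le CQ_o$. Therefore
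$$\iint\mathcal K_0|h(\xi)-h(\xi')|^2\le CQ_o.$$
Now $\mathcal K_0\ge c$ for $|\xi-\xi'|\le\ell_0/4$. Chaining boundedly many overlapping caps on the connected sphere gives $\int_{S_o}|h-h_0|^2\le CQ_o$. Integrate over $o$. ∎

**Lemma 8.** *Let $c_h$ be the $m$-mean of $h$. Then*
$$\int|h-c_h|^2dm\le C\big(Q(h)+[h]^2\big).$$
*If $|\lambda|\ge\lambda_0$, where $0<\lambda_0\le1$, then also $\int|h|^2dm\le C\lambda_0^{-2}(Q(h)+[h]^2)$.*

*Proof.* We claim that, for $d(\pi v,o)\le\ell_0\sigma(o)$,
$$|h(v)-h_0(o)|\le G^Lh(v)+2H(v)+H(v_o).$$
If $\nu(o)=1$, then $|h(v)|\le2H(v)$ and $|h_0(o)|\le H(v_o)$. If $\nu(o)<1$, then $d(\pi v,o)\le L\rho(\pi v)$ and $|\lambda b_{-v}(o)|\le\nu(o)$. Comparing $h(v)$ with $e^{i\lambda b_{-v}(o)}h(v_o)$ then proves the claim, up to a harmless factor $L^\alpha$ in the first term.

Put
$$O(o)=\sigma(o)^{-n}\int_{d(\pi v,o)\le\ell_0\sigma(o)}|h(v)-h_0(o)|^2dm(v).$$
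Unfolding, (7), (9) and Lemma 7 give $\int_NO/\sigma\le C(Q(h)+[h]^2)$.

Let $u(o)$ be the average of $h$ with respect to the weight $\chi\big(2d(o,\pi v)/(\ell_0\sigma(o))\big)\,dm(v)$. The normalized weight is $O(\sigma^{-n})$, and its Lipschitz constant in $o$ is $O(\sigma^{-n-1})$. So $u$ is bounded and locally Lipschitz on $N$, and almost everywhere
$$|u-h_0|^2+\sigma^2|\nabla u|^2\le CO.$$
Write $h=(h-h_0)+(h_0-u)+u$. Apply Lemma 7 to the first term and (P) to the last. This proves the first assertion.

That assertion and Lemma 7 give $|c_h|^2\int\nu^2dm\le C(Q(h)+[h]^2)$. If $|\lambda|\ge\lambda_0$, then $\nu\ge\lambda_0\sigma$. By Jensen's inequality, the mean of $\sigma^2$ is at least $\Sigma^{-2}$. The second assertion follows. ∎

### 3.3 The damping operator

In the coordinates of Lemma 5, put
$$D_oh(v)=w_o(v)\,\frac{\chi(s/\rho(o))}{\rho(o)}\,\kappa(\xi,\eta)\,e^{-i\lambda s}E_o(\xi,\eta),$$
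extended by zero outside $\Omega_o$. On its support, $d(\pi v,o)\le L\rho(\pi v)$. Define
$$Dh(v)=\int_{\tilde N}\frac{\sigma(v)}{\sigma(o)}D_oh(v)\,do.$$
This function is continuous and $\Gamma$-invariant, and it depends linearly on $h$.

**Lemma 9.** *For $h\in\mathcal B$:*

*(a) $Dh\in\mathcal B$ and $\|Dh\|_{\mathcal B}\le CQ(h)^{1/2}$;*

*(b) $\operatorname{Re}\langle Dh,h\rangle\ge Q(h)-CQ(h)^{1/2}[h]$;*

*(c) $\big|\int(f\circ\varphi_t)\,Dh\,d\mu\big|\le Ce^{-ct}\|f\|_\theta\,\mu(M)^{1/2}Q(h)^{1/2}$ for $t\ge0$.*

*Proof.* (a) Let $v'=v_y$, where $d(y,\pi v)=\delta\rho(\pi v)$ and $\delta\le1$. Only points $o\in B(\pi v,3L\rho)$ contribute to $Dh(v)$ or $Dh(v')$. For these points $\xi'=\xi=v_o$. Lemma 5(iii) gives $|\eta'-\eta|\le C\ell\delta^\beta$, and then
$$|\Delta(\zeta,\eta')-\Delta(\zeta,\eta)|\le C\sigma\ell^2\delta^\alpha\quad\text{for }|\zeta-\xi|\le C\ell.\tag{13}$$
Since $b_{-v'}=b_{-v}-b_{-v}(y)$, we have
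$$s'-s=b_{-v}(y)+\Delta(\xi,\eta')-\Delta(\xi,\eta).$$
By (6) and (13),
$$|s'-s|\le C\rho\delta^\alpha,\qquad e^{i\lambda b_{-v}(y)}e^{-i\lambda s'}=e^{-i\lambda s}\big(1+O(\delta^\alpha)\big).$$
The amplitude $\frac{\sigma(v)}{\sigma(o)}w_o\,\rho^{-1}\chi(s/\rho)\,\kappa$ is $O(\sigma^{1-n}\rho^{-1}\ell^{1-n})=O(\rho^{-n})$. By these estimates, (5) and Lemma 5(iv), it changes by $O(\delta^\alpha\rho^{-n})$ from $v$ to $v'$.

It remains to estimate $E_o$. Write
$$E_o(\xi,\eta)=e(\xi,\eta)-\int\kappa(\zeta,\eta)e(\zeta,\eta)\,d\zeta,\qquad e(\zeta,\eta)=e^{i\lambda\Delta(\zeta,\eta)}h(\zeta)-h_0(o).$$
By (6) and (13), $|e(\zeta,\eta)|\le CH(\zeta)$ and $|e(\zeta,\eta')-e(\zeta,\eta)|\le C\delta^\alpha H(\zeta)$. Hence
$$|E_o(\xi,\eta)|+\delta^{-\alpha}|E_o(\xi,\eta')-E_o(\xi,\eta)|\le CH^*(\xi),$$
where
$$H^*(\xi)=H(\xi)+\ell^{1-n}\int_{|\zeta-\xi|\le C\ell}H(\zeta)\,d\zeta.$$
Altogether,
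$$\int_{\tilde N}\frac{\sigma(v)}{\sigma(o)}|D_oh(v)|\,do+G(Dh)(v)\le C\mathcal AH^*(v).\tag{14}$$
The function $H^*$ is bounded, and $\|H^*\|\le C\|H\|$. Now use (8) and Lemma 7.

(b) By unfolding,
$$\langle Dh,h\rangle=\int_N\frac{do}{\sigma(o)}\int_{\tilde M}D_oh\;\overline h\,dm.$$
Replace $h(v)$ in the conjugated factor by $e^{i\lambda b_{-v}(o)}h(v_o)=e^{i\lambda(\Delta-s)}h(\xi)$. By (14), the total error is at most
$$C\|\mathcal AH^*\|\,\|G^Lh\|\le CQ(h)^{1/2}[h].$$
By Lemma 5(iv) and (12), the inner integral becomes
$$\iint\kappa\,E_o\,\overline{e^{i\lambda\Delta}h(\xi)}\,d\xi\,d\eta=Q_o.$$

(c) The vectors $v$ and $\varphi_s\eta$ have the same Busemann function, namely $b_\eta+s$. Since $\tau(0,t)\ge t$, Lemma 4(iii) gives
$$|f(\varphi_tv)-f(\varphi_{t+s}\eta)|\le Ce^{-ct}\|f\|_\theta$$
almost everywhere on the support of $D_oh$. By Lemma 5(iv) and (12), a bounded function of $(\eta,s)$ alone integrates to zero against $D_oh\,dm$. Thus, for almost every $o$,
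$$\Big|\int(f\circ\varphi_t)D_oh\,dm\Big|\le Ce^{-ct}\|f\|_\theta\,Q_o^{1/2}.$$
Unfold and apply Cauchy–Schwarz in $o$. ∎

## 4. Proof of Theorem B

For $g\in\mathcal B$ put $\mathcal N(g)=\|g\|_{L^2(m)}+[g]$. Since $G(\sigma g)\le2\sigma Gg+\sigma|g|$, we have $\|\sigma g\|_{\mathcal B}\le C\mathcal N(g)$.

**Proposition 10.** *There is $\varepsilon_1>0$ with the following property. Let $g\in\mathcal B$ and $0<\omega\le1$. Assume either that $\lambda=0$ and $\int g\,dm=0$, or that $|\lambda|\ge\lambda_0>0$. Then there are $h,e\in\mathcal B$, with $h$ of class $C^1$ along orbits, such that*
$$\sigma g=\sigma(X+i\lambda)h+\varepsilon_1Dh+e,$$
$$\mathcal N(h)+Q(h)^{1/2}\le C_*\mathcal N(g),\qquad\|e\|\le C_*\sqrt\omega\,\mathcal N(g).$$
*In the first case we may take $\int h\,dm=0$. In the second case $C_*$ may depend on $\lambda_0$.*

*Proof.* For $0\le\varepsilon\le1$, let $T_\varepsilon=I+\varepsilon D\mathcal T$. This operator is bounded on $\mathcal B$, because $\|D\mathcal Tk\|_{\mathcal B}\le C\|\mathcal Tk\|\le C\|k\|/\omega$.

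Given $k\in\mathcal B$, write $h=\mathcal Tk$, $q=T_\varepsilon k=k+\varepsilon Dh$ and $Q=Q(h)$. Lemmas 6 and 9(a) give
$$[h]+\|k\|_{\mathcal B}\le C\|q\|_{\mathcal B}+C\varepsilon Q^{1/2}.\tag{15}$$
Insert this in Lemma 9(b). There is $\varepsilon_1>0$, independent of $\lambda$ and $\omega$, such that for $\varepsilon\le\varepsilon_1$,
$$\operatorname{Re}\langle Dh,h\rangle\ge\tfrac12Q-C\|q\|_{\mathcal B}^2.$$
Pairing $q=k+\varepsilon Dh$ with $h$ gives the energy estimate
$$\omega\|h\|^2+\tfrac\varepsilon2Q\le|\langle q,h\rangle|+C\|q\|_{\mathcal B}^2.\tag{16}$$

*Existence.* Use $|\langle q,h\rangle|\le\omega\|h\|^2+\|q\|^2/\omega$ in (16). With (15), this gives
$$\|k\|_{\mathcal B}\le C\omega^{-1/2}\|T_\varepsilon k\|_{\mathcal B}\qquad(0\le\varepsilon\le\varepsilon_1).$$
This bound passes to the completion of $\mathcal B$. Since $T_0=I$, the method of continuity shows that $T_{\varepsilon_1}$ is invertible on the completion. Hence $T_{\varepsilon_1}\mathcal B$ is dense in $\mathcal B$. Take $\varepsilon=\varepsilon_1$, and choose $k\in\mathcal B$ with $\|q-\sigma g\|_{\mathcal B}\le\omega\mathcal N(g)$.

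*Uniform bounds.* We now have $\|q\|_{\mathcal B}\le C\mathcal N(g)$. Also $\langle\sigma g,h\rangle=\int g\overline h\,dm$, and in the first case we may replace $h$ by $h-c_h$ in this integral. In both cases Lemma 8 and (15) give
$$|\langle q,h\rangle|\le C\mathcal N(g)\big(Q^{1/2}+\mathcal N(g)\big)+\omega\mathcal N(g)\|h\|.$$
Then (16) and (15) yield
$$\omega\|h\|^2+Q+[h]^2\le C\mathcal N(g)^2.$$
Put $e=\sigma g-q+\omega h$. The equation and the bound on $e$ follow.

In the first case, now replace $h$ by $h-c_h$. Since $\lambda=0$, this changes none of $Xh$, $Dh$, $Q(h)$ and $[h]$. In both cases Lemma 8 bounds $\|h\|_{L^2(m)}$. ∎

### Continuation of the Laplace transform

Let $V=m(M)$ and $\|f\|_\theta\le1$. For $g\in L^1(m)$ and $\operatorname{Re}z>0$, put
$$\mathcal L_z(g)=\int_0^\infty e^{-zt}\int(f\circ\varphi_t)\,g\,dm\,dt.$$

Take $g,h,e$ as in Proposition 10. The function $\sigma Xh$ is bounded, so $Xh\in L^1(m)$. Integration by parts in $t$ gives $\mathcal L_z((X+z)h)=\int fh\,dm$. Therefore
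$$\mathcal L_z(g)=B_z(h)+(i\lambda-z)\mathcal L_z(h)+\mathcal L_z(e/\sigma),$$
where
$$B_z(h)=\int fh\,dm+\varepsilon_1\mathcal L_z(Dh/\sigma).$$
By Lemma 9(c), $B_z(h)$ is holomorphic on a fixed half-plane $\operatorname{Re}z>-c_2$, and is bounded there by $CV^{1/2}C_*\mathcal N(g)$. Moreover $|\mathcal L_z(e/\sigma)|\le\mu(M)^{1/2}\|e\|/\operatorname{Re}z$.

Apply the proposition repeatedly, each time to the previous solution. This gives $g=g_0,g_1,g_2,\dots$ with $\mathcal N(g_j)\le C_*^j\mathcal N(g)$. For $|z-i\lambda|<\min(c_2,1/(2C_*))$ and $\operatorname{Re}z>0$, we obtain
$$\mathcal L_z(g)=\sum_{j\ge0}(i\lambda-z)^jB_z(g_{j+1})+O\Big(\frac{C_*\sqrt{\omega V}\,\mathcal N(g)}{\operatorname{Re}z}\Big).$$
The series is holomorphic on the whole disc. It is bounded there by $CC_*V^{1/2}\mathcal N(g)$, uniformly in $\omega$. Let $\omega\to0$. By Montel's theorem, $\mathcal L_z(g)$ extends holomorphically to the disc with the same bound.

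Now let $\|g\|_\theta\le1$ and $\int g\,dm=0$. By (5), $Gg\le C(1+|\lambda|)$, so $\mathcal N(g)\le CV^{1/2}(1+|\lambda|)$.

First take $\lambda=0$. This gives an extension to a disc about $0$, whose radius we call $2\lambda_0\le1$. Then take all $\lambda$ with $|\lambda|\ge\lambda_0$, which gives discs of one fixed radius. The extensions agree on overlaps. Thus, for some $c_3\in(0,1)$, the function $\mathcal L_z(g)$ is holomorphic near $\{\operatorname{Re}z\ge-c_3\}$ and
$$|\mathcal L_z(g)|\le CV(1+|z|)\qquad(|\operatorname{Re}z|\le c_3).\tag{17}$$

### Inversion

Let $\mathcal C(t)=\int(f\circ\varphi_t)g\,d\hat m$ for $t\ge0$, and $\mathcal C(t)=0$ for $t<0$. Let $\phi$ be a smooth probability density supported in $(0,1)$. For $0<\delta\le1$, put $\phi_\delta(t)=\delta^{-1}\phi(t/\delta)$.

On the strip in (17), the Laplace transform of $\phi_\delta$ is $O((1+\delta|z|)^{-3})$. Moving the inversion contour to $\operatorname{Re}z=-c_3$ gives
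$$|\mathcal C*\phi_\delta(t)|\le C\delta^{-2}e^{-c_3t}.$$

Finally, $d_\star(v,\varphi_sv)\le\int_0^s\sigma(\varphi_uv)^{-1}du$, and the right side has $\hat m$-mean $\Sigma s$. By Jensen's inequality,
$$|\mathcal C(t)-\mathcal C*\phi_\delta(t)|\le(\Sigma\delta)^\theta\qquad(t\ge1).$$
Choosing $\delta=e^{-c_3t/3}$ proves (1). ∎

## 5. The Poincaré inequality and applications

**Lemma 11.** *Let $N$ be admissible with amenable ends. Every Lipschitz $\phi\ge0$ with compact support in $N\setminus N_0$ satisfies*
$$\int\phi/\sigma\le C\int|\nabla\phi|.\tag{18}$$
*The same holds, with the same constant, on the preimage of $N\setminus N_0$ in any cover.*

*Proof.* Consider the measurable vector fields $Z$ on $\tilde N$ with $|Z|\le1$ and $\operatorname{div}Z\ge c_1/\sigma$ in the sense of distributions. They form a convex, weak-* compact, $\Gamma$-invariant set. By (4), it contains $\nabla b_v$.

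Let $\tilde E$ be a component of the preimage of a component $E$ of $N\setminus N_0$. Its stabilizer in $\Gamma$ is amenable, so it fixes some $Z$ in this set. That field descends to $E$ and lifts to any cover of $E$. Integration by parts gives (18). ∎

**Proof of Theorem C.** Let $N'=\Gamma'\backslash\tilde N$ be a finite cover, possibly $N$ itself. It has the same constants $a$ and $\Sigma$ as $N$, so it suffices to bound its constant in (P).

Taking $\phi=|u|^2$ in (18) and applying Cauchy–Schwarz gives
$$\int_{N'}|u|^2/\sigma\le C\int_{N'}\sigma|\nabla u|^2.\tag{19}$$
This extends to all bounded locally Lipschitz $u$ vanishing near the preimage of $N_0$. Indeed, take compactly supported cutoffs $\chi_j$ that are $1$-Lipschitz for $d_\star$ and equal to $1$ on larger and larger balls. Then $\int\sigma|\nabla\chi_j|^2\to0$, because $\sigma^{-1}$ is integrable.

Fix a compactly supported cutoff $\chi_0$ on $N$ that equals $1$ near $N_0$. Let $N_1'\subset N'$ be the preimage of its support. For any bounded locally Lipschitz $u$ and any constant $u_0$, apply (19) to $(1-\chi_0)(u-u_0)$. This gives
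$$\int_{N'}|u-u_0|^2\le C\int_{N'}\sigma|\nabla u|^2+C\int_{N_1'}|u-u_0|^2.\tag{20}$$

The spectral gap hypothesis says that, for a fixed finite set $F\subset\Gamma$ and a fixed $P_0$,
$$\inf_{u_0}\sum_{\gamma\in\Gamma'\backslash\Gamma}|x_\gamma-u_0|^2\le P_0\sum_{\gamma\in\Gamma'\backslash\Gamma}\ \sum_{s\in F}|x_\gamma-x_{\gamma s}|^2$$
for all families $(x_\gamma)$. For $N'=N$ this is trivial.

Choose a relatively compact open set $B\subset\tilde N$ whose projection contains $\operatorname{supp}\chi_0$. Choose a connected, relatively compact, smooth domain $B'$ containing $B$ and every $sB$, $s\in F$. Let $x_\gamma$ be the mean of $u$ over $\gamma B$. The ordinary Poincaré inequality on $B'$ gives
$$\int_{\gamma B}|u-x_\gamma|^2+\sum_{s\in F}|x_\gamma-x_{\gamma s}|^2\le C\int_{\gamma B'}\sigma|\nabla u|^2.$$
Sum over the cosets. The sets $\gamma B'$ cover points of $N'$ with multiplicity at most that of $B'\to N$. So, for a suitable $u_0$, the last term of (20) is at most $C\int_{N'}\sigma|\nabla u|^2$, with $C$ independent of the cover. ∎

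**Proof of Theorem A.** The hypotheses give $\sup K<0$, and in dimension two they imply (A1)–(A3). The ends are punctured discs, so they are amenable. By Theorem C, it remains to show that $\sigma^{-1}$ is integrable near each puncture $p$. Since $\sigma\le1$, this also gives finite area.

Fix a coordinate disc about $p$. For small $\epsilon$, take a smooth loop that winds once around $p$ within distance $\epsilon$ of $p$. Divide it into arcs of length at most $\epsilon$. Join the division points to a base point on the loop by paths in $S$ of length at most $3\epsilon$.

This writes the loop, inside the punctured disc, as a product of piecewise smooth loops of length at most $7\epsilon$. One of them has nonzero winding number around $p$. Let $O_\epsilon$ be the component of its complement that contains $p$. The sets $O_\epsilon$ shrink to $p$ as $\epsilon\to0$, and $\partial O_\epsilon$ lies in a curve of length at most $7\epsilon$.

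Let $\chi_1$ be a fixed cutoff supported in the disc and equal to $1$ near $p$. Apply (18) to $\chi_1\min(1,d(\cdot,O_\epsilon)/t)$ and let $t\to0$. This gives
$$\int_{S\setminus \overline{O_\epsilon}}\chi_1/\sigma\le C\int|\nabla\chi_1|+C\epsilon.$$
Now let $\epsilon\to0$. ∎

**Proof of Corollary D.** In each case we apply Theorem C.

1. In a horn, the sectional curvatures lie between $-r^2/x^2$ and $-r(r-1)/x^2$, and $|\nabla R|=O(x^{-3})$. So $N$ is admissible, $\sigma\asymp x$, and $\sigma^{-1}$ is integrable. The group $\pi_1(F)$ is virtually abelian.

   Such manifolds exist in every dimension. In each cusp $dt^2+e^{2t}g_F$ of a finite-volume hyperbolic manifold, replace $e^t$, for $t$ very negative, by a function with positive first and second derivatives that is a multiple of $(t-t_0)^r$ near a finite endpoint $t_0$.

2. Here $\sigma\asymp1$ and (A3) is vacuous. By the Margulis lemma, $N$ is the union of a compact set and finitely many cusps with virtually nilpotent fundamental groups [BGS, §10].

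3. By results of Wolpert, as quoted in [BMMW2], the Weil–Petersson metric satisfies the hypotheses of the theorem of [BMMW2] stated in §1. So the proof of Theorem A shows that Theorem C applies to the thrice-punctured sphere $\Gamma(2)\backslash\mathbb H$.

   By Selberg's bound $\lambda_1\ge3/16$, the Schreier graphs of its covers $\Gamma(2q)\backslash\mathbb H$ have a uniform spectral gap [Lu, Ch. 4]. So (1) holds uniformly on these covers. Lifting observables gives the same estimate on $\Gamma(q)\backslash\mathbb H$. ∎

**Hypothesis (P) cannot be dropped.** Let $N$ be an infinite cyclic cover of a closed hyperbolic $3$-manifold. Let $\phi:N\to\mathbb R$ be a smooth function that increases by $1$ under the deck generator. Multiply lengths by $e^u=(1+\epsilon^2\phi^2)^{-1/3}$.

For small $\epsilon$, the first three derivatives of $u$ are uniformly small. So the new metric satisfies (A1) and (A2), with $\sigma\asymp e^u$. It is complete, and $\int\sigma^{-1}\asymp\sum j^{-4/3}<\infty$.

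The set $\{\phi\ge j\}$ has volume $\asymp1/j$ and lies at distance at least $cj^{1/3}$ from $\{\phi\le0\}$. Take cutoffs supported in these two sets, with bounded $d_\star$-Lipschitz norms. At time $t=\frac c2j^{1/3}$ no geodesic has passed from one support to the other. Their correlation therefore has size $\asymp t^{-3}$, and (1) fails.
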